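\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ovt}{\mathbin{\bar{\otimes}}}
\newcommand{\wt}{\widetilde}
\newcommand{\Lt}[1]{\widetilde{L}(#1)}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{\textbf{On the uniqueness of crossed product decompositions of $\mathrm{II}_1$ factors}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every trace preserving action of a countable group $\Lambda$ on a separable tracial von Neumann algebra extends to an outer action on a $\mathrm{II}_1$ factor $A$ for which all crossed product decompositions of $M=A\rtimes\Lambda$ can be described. If $M=B\rtimes\Gamma$, where $B$ is any factor and $\Gamma$ is any group without non-trivial finite normal subgroups, then $\Gamma$ is a quotient of $\Lambda$ and $\U(A)\cdot\Lambda$ can be conjugated into $\U(B)\cdot\Gamma$. The group $\Lambda$ is arbitrary and may be amenable. We also describe the regular subalgebras of $M$. In particular, there are $\mathrm{II}_1$ factors in which every regular subalgebra is finite dimensional or has finite index.
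\end{abstract}

\section{INTRODUCTION}
A trace preserving action of a countable group $\Lambda$ on a tracial von Neumann algebra $A$ gives rise to the \textit{crossed product} $M=A\rtimes\Lambda$, generated by $A$ and unitaries $\{v_\lambda\}_{\lambda\in\Lambda}$. The same algebra may have many other decompositions $M=B\rtimes\Gamma$, and one would like to know what they have in common.

Some ambiguity is always present. For every normal subgroup $\Lambda_0\subset\Lambda$, the algebra $M$ is a cocycle crossed product of $A\rtimes\Lambda_0$ by $\Lambda/\Lambda_0$. When $A$ and $\Lambda$ are amenable and $M$ is a $\mathrm{II}_1$ factor, Connes' theorem \cite{Co} shows that $M$ does not depend on the action at all.

For non-amenable groups, Popa's deformation/rigidity theory \cite{Po} has produced actions and groups which are completely remembered by their von Neumann algebras; see \cite{Io}, \cite{IPV}, \cite{CIOS}. These theorems compare $M$ with crossed products in which $B$ is of a prescribed kind, namely abelian or equal to $\C$. They also depend on special properties of the acting group.

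Less is known when both $B$ and $\Gamma$ are arbitrary. Hashiba \cite{Ha} extended the height criterion of \cite[Theorem 3.1]{IPV} to this setting. Under i.c.c.\ and weak mixing assumptions, he showed that $\U(B)\cdot\Gamma$ can be conjugated into $\U(A)\cdot\Lambda$ as soon as its elements have Fourier coefficients of uniformly positive size. This last condition has to be verified separately. Recently, Fern\'andez Quero, Ioana and Tan \cite{FIT} found the first $\mathrm{II}_1$ factors which are not crossed products of an infinite dimensional algebra by an infinite group.

In this paper we show that every countable group has actions whose crossed products have only the unavoidable decompositions. Our main result is the following.

\begin{thm}\label{main}
Let $\Lambda\curvearrowright A_0$ be a trace preserving action of a countable group on a separable tracial von Neumann algebra. It extends to an outer action on a separable $\mathrm{II}_1$ factor $A\supset A_0$ such that $M=A\rtimes\Lambda$ has the following property.

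Let $M=B\rtimes\Gamma$ be any cocycle crossed product decomposition, with canonical unitaries $\{u_g\}_{g\in\Gamma}$. Assume that $B$ is a factor and that $\Gamma$ has no non-trivial finite normal subgroup. Then there are $U\in\U(M)$ and a surjective homomorphism $\delta:\Lambda\to\Gamma$ such that
\[U(A\rtimes\ker\delta)U^*=B\quad\text{and}\quad Uv_\lambda U^*\in\U(B)u_{\delta(\lambda)}\ \text{ for all }\lambda\in\Lambda.\]
\end{thm}

Suppose, for example, that all proper quotients of $\Lambda$ are finite, as for $\mathbb Z$, $\mathrm{PSL}_3(\mathbb Z)$ or a simple group, and that $\Gamma\neq\{e\}$. Then $\delta$ is an isomorphism and the two actions are cocycle conjugate. Theorem \ref{general} removes the assumption on $\Gamma$, and Theorem \ref{regular} treats algebras $B$ with a center. The factor $A$ is constructed for the purpose and is not amenable; we make no claim about the crossed product $A_0\rtimes\Lambda$ itself.

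As an application we obtain $\mathrm{II}_1$ factors which are simple in the sense of group theory, with regular subalgebras playing the role of normal subgroups. To our knowledge these are the first examples.

\begin{thm}\label{simple}
Every separable tracial von Neumann algebra embeds into a separable $\mathrm{II}_1$ factor in which every regular von Neumann subalgebra is finite dimensional or has finite index.
\end{thm}

The approach of \cite{FIT} is to classify embeddings of $M$ into $M\ovt M$. For a cocycle action, $L(\Gamma)$ need not be a subalgebra of $M$, and the dual coaction takes values in the tensor product of $M$ with an unknown algebra. We therefore study embeddings $M\to M\ovt N$ for arbitrary tracial $N$ (Theorem \ref{embedding}).

The use of comultiplications comes from \cite{PV10}, \cite{Io}, \cite{IPV}, and the use of amalgamated free products to remove symmetries comes from \cite{IPP}. Diagonal subgroups of direct products were used to recover group elements in \cite{BV} and \cite{CI}. We use a diagonal in a product of three groups, which allows us to dispense with heights and with weak mixing assumptions on $N$ (Proposition \ref{grouplike}). The last step of that proposition follows \cite[Lemma 3.4 and Remark 3.5]{Ha}.

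\section{PRELIMINARIES}
\subsection{Terminology}
All groups are countable and all tracial von Neumann algebras are separable. We write $\tau$ for the trace and $E_Y$ for the trace preserving conditional expectation onto $Y$. We identify a group with the canonical unitaries of its von Neumann algebra. A subalgebra $B\subset M$ is \textit{regular} if its normalizer generates $M$. It has \textit{finite index} if $L^2(M)$ is a finitely generated right $B$-module.

When a tracial von Neumann algebra $N$ is fixed, we write
\[\wt Y=Y\ovt N,\qquad \Lt{G}=L(G)\ovt N,\]
and we identify $N$ with $1\otimes N$. Conditional expectations are applied to matrices entrywise. Since $M_n(\wt Y)=Y\ovt M_n(N)$, statements valid for every $N$ also apply to matrices.

The \textit{compact part} of a unitary representation is the closed span of its finite dimensional subrepresentations. The invariant vectors of a tensor product lie in the tensor product of the compact parts. The compact part of a permutation representation is spanned by the points with finite orbit. A representation is \textit{weakly mixing} if its compact part is zero, and then it tends weakly to zero along some sequence of group elements.

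\subsection{Popa's intertwining technique}
\begin{thm}[\cite{Po}]\label{popa}
Let $Y\subset M$ and $\cP\subset pMp$ be subalgebras of a tracial von Neumann algebra, and let $\mathcal G\subset\U(\cP)$ be a group generating $\cP$. The following are equivalent.
\begin{enumerate}
\item There is no sequence $x_\nu\in\mathcal G$ with $\|E_Y(ax_\nu b)\|_2\to0$ for all $a,b\in M$.
\item There are a normal $*$-homomorphism $\psi:\cP\to M_n(Y)$ and a non-zero partial isometry $v\in M_{1,n}(pM)$ with $xv=v\psi(x)$ for all $x\in\cP$.
\end{enumerate}
We then write $\cP\prec_MY$.
\end{thm}

We always choose $\psi$ so that $\psi(1)$ is the support of $E_Y(v^*v)$. The projections $vv^*$ and $v^*v$ commute with $\cP$ and $\psi(\cP)$, respectively. If $\cP\nprec Y_i$ for countably many $Y_i$, then one sequence in $\mathcal G$ works for all of them. If $\cP\prec Y$ and $Y_0\subset Y$ has finite index, then $\cP\prec Y_0$. See \cite[Section 3]{Va08} for these facts.

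\begin{lem}\label{conj}
Let $M_1\subset M_2$ be $\mathrm{II}_1$ factors and $\cP\subset\wt M_2$ a unital subalgebra.
\begin{enumerate}
\item Let $V\in M_{1,\infty}(\wt M_2)$ be a partial isometry with $V^*\cP V\subset M_\infty(\wt M_1)$. Then there is a partial isometry $u\in\wt M_2$ with $uu^*=VV^*$ and $u^*\cP u\subset\wt M_1$.
\item Assume that every non-zero projection in $\cP'\cap\wt M_2$ dominates a projection $vv^*\in\cP'$, where $v\in M_{1,n}(\wt M_2)$ is a non-zero partial isometry with $v^*\cP v\subset M_n(\wt M_1)$. Then $\cP$ is unitarily conjugate into $\wt M_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Both $\wt M_1$ and $\wt M_2$ are of type $\mathrm{II}_1$ with center $Z(N)$. The center valued trace of $V^*V\in M_\infty(\wt M_1)$ equals that of $VV^*$, so it is at most $1$. Hence $V^*V=WW^*$ for some $W\in M_{\infty,1}(\wt M_1)$, and we take $u=VW$. For the second statement, choose a maximal family $(v_k)$ with orthogonal ranges and apply the first statement to the row $V=(v_k)$.
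\end{proof}

\subsection{Structural results}
We use the following known theorems. See \cite{OP} for relative amenability.

\begin{thm}\label{afp}
Let $M=M_1*_YM_2$ be a tracial amalgamated free product.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.1]{IPP})} Let $\cP\subset pM_1p$ satisfy $\cP\nprec_{M_1}Y$. A $\cP$-$M_i$-subbimodule of $pL^2(M)$ which is finitely generated over $M_i$ is contained in $L^2(M_1)$ if $i=1$, and is zero if $i=2$.
\item \textup{(\cite[Theorem 4.3]{IPP}, see also \cite[Theorem 5.4]{PV10})} If $\cP\subset pMp$ is generated by a representation of a property (T) group, then $\cP\prec M_1$ or $\cP\prec M_2$.
\item \textup{(\cite[Theorem A]{Va14})} Let $\cP\subset M$ be amenable relative to $M_1$, and let $\mathcal N$ be the algebra generated by its normalizer. Then $\cP\prec Y$, or $\mathcal N\prec M_i$ for some $i$, or $\mathcal N$ is amenable relative to $Y$.
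\end{enumerate}
\end{thm}

A subalgebra which is generated by a representation of a property (T) group and is amenable relative to $Y$ satisfies $\cP\prec Y$. Indeed, almost central vectors in the basic construction are then close to central ones. With this remark, the second statement below follows from \cite[Theorem 1.4]{PV14}; see \cite[Lemma 5.2]{KV}. The first is \cite[Lemma 1]{HPV}.

\begin{thm}\label{solid}
Let $\cP_1,\cP_2\subset p\Lt{G}p$ be generated by representations of property (T) groups.
\begin{enumerate}
\item If $G$ is a free group, then $\cP_1\prec N$.
\item If $G$ is hyperbolic and $\cP_1,\cP_2$ commute, then $\cP_1\prec N$ or $\cP_2\prec N$.
\end{enumerate}
\end{thm}

\subsection{Crossed products}
A \textit{cocycle crossed product decomposition} $M=B\rtimes\Gamma$ consists of a subalgebra $B$ and unitaries $\{u_g\}_{g\in\Gamma}$ normalizing $B$, which together generate $M$ and satisfy $u_e=1$, $u_gu_h\in\U(B)u_{gh}$ and $E_B(u_g)=0$ for $g\ne e$. Every irreducible regular subfactor gives such a decomposition. If $B$ is a $\mathrm{II}_1$ factor, then every amplification of $B\subset M$ is again a decomposition with group $\Gamma$. The \textit{dual coaction} is
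\[\Delta:M\to M\ovt N,\qquad \Delta(bu_g)=bu_g\otimes g,\qquad\text{where }N=L(\Gamma).\]

\begin{lem}\label{dual}
The dual coaction has the following properties.
\begin{enumerate}
\item If a bounded sequence $x_\nu\in M$ tends weakly to $0$, then $\|E_N(a\Delta(x_\nu)b)\|_2\to0$ for all $a,b\in\wt M$.
\item If $M\nprec_MY$, then $\Delta(M)\nprec_{\wt M}\wt Y$.
\item If $\cP\subset M$ and $\Delta(\cP)$ is unitarily conjugate into $M\otimes1$, then $\cP\prec_MB$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), it suffices by approximation to take $b=1$ and $a=c\otimes1$ with $c\in Bu_g$. Then $E_N(a\Delta(x))=\tau(cx)g^{-1}$. For (2), apply Theorem \ref{popa} to the group $\bigcup_g\U(B)u_g$, whose elements $x$ satisfy $\Delta(x)\in x\otimes\Gamma$. For (3), note that $E_{M\otimes1}((1\otimes g)\Delta(x))=E_B(xu_g)u_g^*\otimes1$. So a sequence witnessing $\cP\nprec B$ is mapped to one witnessing $\Delta(\cP)\nprec M\otimes1$.
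\end{proof}

\section{PROOF OF THE MAIN THEOREM}
We begin with the groups used in the construction. For a group $K$ with trivial center, set
\[G=K^3,\qquad T=\{(k,k,k)\mid k\in K\},\qquad H=G\rtimes\langle s\rangle,\qquad C=T\times\langle s\rangle,\]
where $s$ is a cyclic permutation of the coordinates. We view $H$ as a subgroup of $\widehat H=\Aut(K)^3\rtimes S_3$ and write $\beta(h)=\beta h\beta^{-1}$ for $\beta\in\widehat H$ and $h\in G$. The coordinates of $h\in G$ are $h_1,h_2,h_3$. The $l$-th factor of $G$ is $K_l$, and $k^{(l)}\in K_l$ is the copy of $k\in K$.

\begin{lem}\label{group}
There is a non-elementary torsion-free hyperbolic group $K$ which is perfect, co-Hopfian, and has property (T) and finite $\mathrm{Out}(K)$, together with a free subgroup $F\subset G$ of infinite rank, such that the following hold.
\begin{enumerate}
\item $F\cap\beta F\beta^{-1}$ is cyclic for all $\beta\in\widehat H\setminus F$, and it is trivial for $\beta=s$.
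\item $F\cap hCh^{-1}=\{e\}$ for all $h\in H$.
\end{enumerate}
\end{lem}
\begin{proof}
Any two non-elementary torsion-free hyperbolic groups have a common quotient of the same kind \cite{Ol}. Let $K$ be such a quotient of a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$ and of the fundamental group of a closed hyperbolic integral homology $3$-sphere. Then $K$ is perfect and has property (T). Hence it is co-Hopfian \cite{Se} and $\mathrm{Out}(K)$ is finite \cite{Pa}. Non-trivial elements of $K$ have cyclic centralizers, so $K$ is i.c.c.

The group $\Aut(K)$ is non-elementary hyperbolic. Its finite normal subgroups commute with $K$ and are therefore trivial. By \cite[Theorem 2.24 and Proposition 2.10]{DGO}, it contains a malnormal free subgroup $\langle a,b\rangle$ of rank two. Choose $m\ge1$ with $a^m,b^m\in K$. Put $n_0=0$ and $n_i=3^im$ for $i\ge1$, and let $J\subset K$ be generated by the elements $a^{n_i}b^{-n_i}$.

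The Stallings graph of $J$ consists of an $a$-ray and a $b$-ray whose $n_i$-th vertices are identified for every $i\ge0$. The label of a non-trivial cyclically reduced loop has a maximal $a$-syllable. Its exponent is some $n_i-n_j$, which determines $(i,j)$. So such a loop is determined by its label. Thus $J$ is free of infinite rank and malnormal in $\langle a,b\rangle$, hence in $\Aut(K)$.

Write $J=J_1*J_2*J_3$ with isomorphisms $\varphi_i:\mathbb F_\infty\to J_i$, and let $F=\{(\varphi_1(x),\varphi_2(x),\varphi_3(x))\mid x\in\mathbb F_\infty\}$. For $\alpha\in\Aut(K)$, the intersection $J_i\cap\alpha J_j\alpha^{-1}$ is trivial unless $i=j$ and $\alpha\in J_i$. This gives (2), since the coordinates of an element of $hCh^{-1}\cap G$ are conjugate in $K$. It also shows that $F\cap\beta F\beta^{-1}$ is trivial unless $\beta\in J_1\times J_2\times J_3$. In the latter case we may multiply $\beta$ by an element of $F$ to get $\beta_1=e$. If $\beta\notin F$, then some $\beta_i$ is non-trivial, and the intersection embeds into its centralizer in $J_i$.
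\end{proof}

We now construct $M$. Split the three minimal projections of $L(\langle s\rangle)$ in the proportions $1:2$, $1:3$ and $1:4$. This gives an algebra $D\cong\C^6$ containing $L(\langle s\rangle)$, whose minimal projections have pairwise different traces. Choose a self-adjoint $d\in D$ with $E_{L(\langle s\rangle)}(d)=0$ and $E_{L(\langle s\rangle)}(d^2)=1$. It is invertible. Set
\[P_0=L(T)\otimes D,\qquad P=L(H)*_{L(C)}P_0.\]
Since $d$ commutes with $C$, the element $d_i=hdh^{-1}$ depends only on $i=hC\in H/C$. The words
\begin{equation}\label{basis}
d_{i_1}\cdots d_{i_n}h\qquad(n\ge0,\ i_k\neq i_{k+1},\ h\in H)
\end{equation}
form an orthonormal basis of $L^2(P)$. Left and right multiplication by $H$ permute this basis.

Let $A_1=A_0\otimes M_2(\C)$, with the trivial action of $\Lambda$ on the second factor, and let $Q=A_1\rtimes\Lambda$. Denote by $\mathsf x,\mathsf y,\mathsf z\in M_2(\C)$ the Pauli matrices. Let $(z_j)_{j\ge1}$ enumerate, with repetitions if necessary, the following unitaries:
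\begin{itemize}
\item $\mathsf x$, $\mathsf y$, $\mathsf z$ and $(\mathsf x+\mathsf y+\mathsf z)/\sqrt3$;
\item $a\otimes\mathsf x$, where $a$ runs through a countable set of unitaries of non-zero trace which generate $A_0$;
\item $v_\lambda$, for $\lambda\neq e$.
\end{itemize}
They have trace zero and generate $Q$. Write $F=\mathop{*}_{j\ge1}(F_j*F_j')$, where all factors are free of rank two, and fix isomorphisms $f\mapsto f'$ from $F_j$ onto $F_j'$. Put
\[F_0=\mathop{*}_{j\ge1}F_j,\qquad S=Q*L(F_0).\]

\begin{lem}\label{free}
The assignments $f\mapsto f$ and $f'\mapsto z_jfz_j^*$, for $f\in F_j$, define a trace preserving embedding of $R=L(F)$ into $S$. We have $E_R|_Q=\tau$. Moreover, $E_R(aQb)$ is finite dimensional for all $a,b$ in a weakly dense $*$-subalgebra of $S$.
\end{lem}
\begin{proof}
Regard $S$ as the free product of $Q$ and the $L(F_j)$. Consider reduced words with letters in $Q\ominus\C$ and in the sets $F_j\setminus\{e\}$. Let $\mathcal K(f_1,\dots,f_m)$ be the closed span of those words whose letters of the second kind are $f_1,\dots,f_m$, in this order. These spaces are mutually orthogonal, and $\mathcal K(\emptyset)=L^2(Q)$.

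An element of $F$ with normal form of length $m\geq1$ is mapped to some $y_0f_1y_1\cdots f_my_m$ with $y_k\in Q$. If $f_k$ and $f_{k+1}$ belong to the same $F_j$, then $y_k\in\{z_j,z_j^*\}$ has trace zero. So the image lies in $\mathcal K(f_1,\dots,f_m)$ and is orthogonal to $Q$. Each of these spaces contains the images of at most $2^m$ elements of $F$. Finally, if $a$ and $b$ are reduced words, then $aQb$ is contained in a finite sum of such spaces.
\end{proof}

We define
\[M=P*_RS,\qquad A=\Big(A_1\cup\bigcup_{\lambda\in\Lambda}v_\lambda Pv_\lambda^*\Big)''.\]
Thus $M$ is generated by $P$ and the $z_j$, and $z_jf=f'z_j$ for all $f\in F_j$.

\begin{lem}\label{structure}
The following statements hold.
\begin{enumerate}
\item $L(F_j)'\cap M=\C$ for every $j\geq 1$. The algebras $P,S,A,M$ are $\mathrm{II}_1$ factors, the action $\Ad v_\lambda$ on $A$ is outer, and $M=A\rtimes\Lambda$.
\item $M\nprec_MS$.
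\item The compact part of $L^2(M)$ is $D$ for $\Ad T$, and it is $\C$ for $\Ad G$.
\item Let $\beta,\beta'\in\widehat H$. If the representation $f\cdot\xi=\beta(f')\xi\beta'(f)^{-1}$ of $F_1$ on $L^2(M)$ is not weakly mixing, then $\beta\in H$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma \ref{group}, the stabilizers of $F\times F$ on the words \eqref{basis} outside $F$ are cyclic. Hence the $R$-bimodule $L^2(P)\ominus L^2(R)$ is a sum of relative tensor products of $L^2(R)$ with itself over abelian subalgebras. So it is weakly contained in the coarse bimodule. The same holds for $L^2(M)\ominus L^2(S)$, which is a sum of bimodules of the form $\mathcal K_1\otimes_R(L^2(P)\ominus L^2(R))\otimes_R\mathcal K_2$. As $L(F_j)$ is a non-amenable factor, its relative commutant lies in $S$. It is then trivial by freeness.

Give degree $\lambda$ to $A_1v_\lambda$ and degree $e$ to $L(F_0)$. A product of such elements is a sum of reduced words of the same total degree, so it has trace zero unless this degree is $e$. The $z_j$ are homogeneous, so $R$ has degree $e$, and $E_R$ vanishes on all other degrees. We can therefore give degree $e$ to $P$ and repeat the argument in $M$. This shows that $\tau(Av_\lambda)=0$ for $\lambda\ne e$, that is, $M=A\rtimes\Lambda$. The other assertions follow from $L(F_1)'\cap M=\C$.

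For the remaining statements, observe that for every subgroup $G_0\subset G$,
\begin{equation}\label{orbit}
L(G_0)\prec_PR\quad\Longrightarrow\quad[G_0:G_0\cap hFh^{-1}]<\infty\ \text{ for some }h\in H.
\end{equation}
Indeed, if all $G_0$-orbits in $H/F$ are infinite, there are $g_\nu\in G_0$ with $g_\nu hF\to\infty$ for all $h\in H$. Then $E_R(a^*g_\nu b)$ is eventually zero for any two words $a,b$ in \eqref{basis}.

(2), (3) By \eqref{orbit} and Lemma \ref{group}(2), we have $L(T)\nprec_PR$. Theorem \ref{afp}(1) gives (2). It also shows that the compact part for $\Ad T$ lies in $L^2(P)$. Since $K$ is i.c.c., the words \eqref{basis} with finite $T$-orbit are $s^\epsilon$ and $ds^\epsilon$, for $\epsilon=0,1,2$. They span $D$, and only $1$ has finite $G$-orbit.

(4) If $L(\beta(F_1'))\prec_PR$, then \eqref{orbit} and Lemma \ref{group}(1) give $h^{-1}\beta\in F$ for some $h\in H$, as required. Otherwise the compact part lies in $L^2(P)$, and one of the words \eqref{basis} has finite orbit. Then there is $h\in H$ with $\beta(f')h=h\beta'(f)$ for all $f$ in a finite index subgroup of $F_1$. So $\beta^{-1}h\beta'$ conjugates these $f$ to $f'$, and it belongs to $F$ by Lemma \ref{group}(1). This is impossible because $F_1$ and $F_1'$ are different free factors of $F$.
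\end{proof}

From now on, $N$ is an arbitrary tracial von Neumann algebra. Let $G_0\subset G$ be an infinite subgroup and $Y\subset M$ a subalgebra. A \textit{representation of $G_0$ over $Y$} is a homomorphism $\psi:G_0\to\U(qM_n(\wt Y)q)$, where $q=\psi(e)$ is a non-zero projection. We call it \textit{mixing} if
\[\|E_N(a\psi(g)b)\|_2\to0\quad\text{as }g\to\infty,\quad\text{for all }a,b\in M_n(\wt M).\]
It suffices to check this for $a,b\in M_n(\wt Y)$. The property passes to infinite subgroups and to cut-downs by commuting projections, and it implies $\psi(G_0)''\nprec N$. When intertwining into $\wt Y$, we identify $\wt Y$ with the appropriate matrix amplification.

\begin{lem}\label{mixing}
Let $\psi$ be a mixing representation of $G_0$.
\begin{enumerate}
\item If $\psi(G_0)''\prec\wt Y$, then the representation $\psi'$ over $Y$ given by Theorem \ref{popa} is mixing.
\item If $G_0$ has property (T), then $\psi(G_0)''\nprec\Lt{G_1}$ for every free subgroup $G_1\subset G$. In particular, $\psi(G_0)''\nprec\wt R$.
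\item If $G_0=G$, then $\psi(G)''\nprec\wt P_0$.
\item If $\psi$ is a representation over $Q$, then $\psi(G_0)''\nprec_{\wt S}\wt R$.
\end{enumerate}
\end{lem}
\begin{proof}
For matrices $a,b$ over $\wt Y$ we have
\[E_N\big(a\psi'(g)E_{\wt Y}(v^*v)b\big)=E_N(av^*\psi(g)vb).\]
Since $\psi'(e)$ is the support of $E_{\wt Y}(v^*v)$, this gives (1). Statement (2) follows from (1) and Theorem \ref{solid}(1). The algebra $L(T)\cong L(K)$ has finite index in $P_0$, so (3) follows from (1) and Theorem \ref{solid}(2), applied to $K_1$ and $K_2$.

For (4), take $a,b\in S$ as in Lemma \ref{free}. The map $x\mapsto E_R(axb)$ is a bounded finite rank operator on $L^2(Q)$, say $x\mapsto\sum_i\tau(\xi_ix)\eta_i$. Then $E_{\wt R}(a\psi(g)b)=\sum_i\eta_i\otimes E_N(\xi_i\psi(g))$ tends to zero in $\|\cdot\|_2$.
\end{proof}

We next study representations over $L(G)$. Write $x\in\Lt{G}$ as $x=\sum_{h\in G}h\otimes x(h)$. For a finite set $\Phi\subset K$, let $\Pi^i_\Phi(x)$ be the part of this sum with $h_i\in\Phi$. A norm bounded subset of $\Lt G$ is \textit{$i$-tight} if $\|x-\Pi^i_\Phi(x)\|_2\to0$ uniformly on it as $\Phi$ increases to $K$.

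Finite sets are $i$-tight. Sums, adjoints and products of $i$-tight sets are $i$-tight; for products, use $\|\Pi^i_\Phi(x)\|\le|\Phi|\,\|x\|$. We will repeatedly use the following observation.
\begin{equation}\label{tight}
\begin{gathered}
\text{If $(x_\nu)$ is $i$-tight for $i=1,2,3$ and $\|x_\nu(h)\|_2\to0$ for every $h\in G$,}\\
\text{then $\|x_\nu\|_2\to0$.}
\end{gathered}
\end{equation}
A representation $\psi$ of $G$ over $L(G)$ has \textit{type} $\sigma\in S_3$ if $\psi(K_l)$ is $i$-tight whenever $i\ne\sigma(l)$. In that case $\Ad s\circ\psi$ has type $s\sigma$.

\begin{lem}\label{types}
Let $\psi$ be a mixing representation of $G$ over $L(G)$. There are projections $p_\sigma\in M_n(\Lt G)$, $\sigma\in S_3$, which commute with $\psi$ and have sum $\psi(e)$, such that $\psi(\cdot)p_\sigma$ has type $\sigma$.
\end{lem}
\begin{proof}
Put $q=\psi(e)$ and $\mathcal M=M_n(\Lt G)$. The elements $y\in q\mathcal M$ for which $\psi(K_l)y$ is $i$-tight form a weakly closed right ideal. Write it as $(q-q_{li})\mathcal M$, with a projection $q_{li}\le q$. This ideal is invariant under left multiplication by the unitaries of $q\mathcal Mq$ which normalize the group $\psi(K_l)$. Hence $q_{li}$ lies in the center of $\psi(G)'\cap q\mathcal Mq$.

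Write $\mathcal M=L(K_i)\ovt\mathcal N_i$, where $\mathcal N_i$ consists of the other two factors and $M_n(N)$. The entries of an intertwiner from a cut-down of $\psi(K_l)''$ into $\mathcal N_i$ belong to the above ideal. Theorem \ref{solid}(2) therefore gives $q_{li}q_{l'i}=0$ for $l\neq l'$. By \eqref{tight} and mixing, $\prod_i(q-q_{li})=0$ for every $l$.

So on each atom of the algebra generated by the $q_{li}$, the matrix $(q_{li})$ has at most one non-zero entry in every column and at least one in every row. It is thus a permutation matrix, and we take $p_\sigma=\prod_lq_{l\sigma(l)}$.
\end{proof}

For $i\ne j$, let $G_{ij}=\{h\in G\mid h_i=h_j\}$.

\begin{lem}\label{escape}
Let $\psi$ be a mixing representation of $T$ over $L(T)$ and let $x\in\psi(e)M_n(\Lt G)\psi(e)$. If $\{\psi(t)x\psi(t)^*\mid t\in T\}$ is $i$-tight and $j$-tight, where $i\neq j$, then $x\in M_n(\Lt{G_{ij}})$. In particular, if $x$ commutes with $\psi(T)$, then $x\in M_n(\Lt T)$.
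\end{lem}
\begin{proof}
We may take $n=1$. Subtracting the conditional expectation, we assume $x\perp\Lt{G_{ij}}$ and prove $x=0$. By Lemma \ref{mixing}(2), there are $t_\nu\in T$ such that the part of $\psi(t_\nu)$ supported on any given coset of a cyclic subgroup tends to zero in $\|\cdot\|_2$. By tightness, it suffices to show that
\[\|\Pi^i_\Phi\Pi^j_\Phi(\psi(t_\nu)y\psi(t_\nu)^*)\|_2\to0\]
for all finite $\Phi$ and all $y\perp\Lt{G_{ij}}$. By approximation we take $y=h\otimes c$ with $h_i\ne h_j$.

Identify $T$ with $K$. If the $i$-th and $j$-th coordinates of $tht'$ lie in $\Phi$, where $t,t'\in T$, then $th_ih_j^{-1}t^{-1}\in\Phi\Phi^{-1}$. This confines $t$ to finitely many cosets of the cyclic centralizer of $h_ih_j^{-1}$. Only the part of the left factor $\psi(t_\nu)$ supported on these cosets contributes, and it tends to zero.
\end{proof}

The following proposition replaces the height criterion.

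\begin{prop}\label{grouplike}
Let $w:G\to\U(\Lt G)$ be a mixing representation with $w(T)\subset\Lt T$. Then there are $U\in\U(\Lt G)$, a finite set $\Theta\subset\widehat H$, projections $n_\beta\in N$ with $\sum_{\beta\in\Theta}n_\beta=1$, and representations $\pi_\beta:G\to\U(n_\beta Nn_\beta)$ such that
\[U^*w(h)U=\sum_{\beta\in\Theta}\beta(h)\otimes\pi_\beta(h)\qquad\text{for all }h\in G.\]
\end{prop}
\begin{proof}
Take $p_\sigma$ from Lemma \ref{types}. By Lemma \ref{escape}, $p_\sigma\in\Lt T$. The mixing representation $w'(h)=\sum_\sigma w(\sigma^{-1}(h))p_\sigma$ has type $\mathrm{id}$ and agrees with $w$ on $T$. Let $\{i,j,l\}=\{1,2,3\}$. Since $T$ normalizes $K_l$, Lemma \ref{escape} gives $w'(K_l)\subset\Lt{G_{ij}}$. Hence
\[w'(G_{ij})\subset\Lt{G_{ij}}.\]

We work in $B(\ell^2(G))\ovt N$. Here $\Lt G$ is the commutant of the right translations $\mathsf r_x$, which are given by $\mathsf r_x\delta_y=\delta_{yx}$. Let $\mathcal A_{ij}\subset\ell^\infty(G)$ be the algebra of functions of $x_i^{-1}x_j$. Any two of these three algebras generate $\mathcal A=\ell^\infty(T\backslash G)$. The automorphism $\alpha_h=\Ad w'(h)$ fixes $\mathcal A_{ij}$ pointwise when $h\in G_{ij}$.

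For $k\in K$, consider
\[\alpha_{k^{(i)}}(\mathcal A_{ij})=\alpha_{k^{(j)}}^{-1}(\mathcal A_{ij}).\]
The left side commutes with $\alpha_{k^{(i)}}(\mathcal A_{jl})=\mathcal A_{jl}$. The right side commutes with $\alpha_{k^{(j)}}^{-1}(\mathcal A_{il})=\mathcal A_{il}$. So this algebra commutes with $\mathcal A$. Since $G=K_iG_{ij}$, it follows that $\alpha_h(\mathcal A)$ commutes with $\mathcal A$ for all $h\in G$.

The algebras $\alpha_h(\mathcal A)$ and the projections $p_\sigma$ therefore generate an abelian von Neumann algebra $L^\infty(\Omega)$. We obtain commuting nonsingular left and right actions of $G$ on $\Omega$, determined by
\[\alpha_h(1_W)=1_{hW},\qquad \mathsf r_x1_W\mathsf r_x^*=1_{Wx}.\]
The functions $x_i^{-1}x_j$ become maps $\xi_{ij}:\Omega\to K$. Almost everywhere, they satisfy
\[\xi_{13}=\xi_{12}\xi_{23},\qquad\xi_{ij}(h\omega x)=x_i^{-1}\xi_{ij}(\omega)x_j\quad(h\in G_{ij},\ x\in G).\]
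Define
\[\delta_\omega(k)=\xi_{12}(\omega)\,\xi_{12}(k^{(1)}\omega)^{-1}=\xi_{13}(\omega)\,\xi_{13}(k^{(1)}\omega)^{-1}.\]
The two expressions agree because $\xi_{23}$ is left $K_1$-invariant. The first shows that $\delta_\omega$ is left $K_3$-invariant, and the second that it is left $K_2$-invariant. For $t\in T$ we get $\delta_{t\omega}(k)=\delta_\omega(t_1^{-1}kt_1)$. Altogether,
\begin{equation}\label{delta}
\delta_{h\omega x}(k)=x_1^{-1}\delta_\omega(h_1^{-1}kh_1)x_1\qquad(h,x\in G).
\end{equation}
Consequently,
\[\delta_\omega(k'k)=\delta_\omega(k)\,\delta_{k^{(1)}\omega}(k')=\delta_\omega(k)\,\delta_\omega(k^{-1}k'k).\]
This says that $\delta_\omega$ is an endomorphism of $K$. There are only countably many endomorphisms.

We claim that $\delta_\omega$ is injective almost everywhere. By \eqref{delta}, its kernel is invariant under both actions. Suppose that it equals $K_0\ne\{e\}$ on a non-null invariant set. This set defines a non-zero projection $p\in\Lt G$ commuting with $w'$. For $k\in K_0$, the element $w'(k^{(1)})p$ commutes with $\mathcal A_{12}$ and $\mathcal A_{23}$, so it belongs to $\Lt T$. These elements form a $2$-tight set supported on $T$, which is therefore $i$-tight for every $i$. As $K_0$ is infinite, this contradicts \eqref{tight} and mixing.

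Since $K$ is co-Hopfian, $\delta_\omega$ is an automorphism. Fix representatives for the finite group $\mathrm{Out}(K)$. We can write uniquely $\delta_\omega(k)=\phi_1(\omega)^{-1}\theta_\omega(k)\phi_1(\omega)$, where $\theta_\omega$ is one of the representatives and $\phi_1(\omega)\in K$. Put $\phi_j=\phi_1\xi_{1j}$ for $j=2,3$. By \eqref{delta}, $\theta_\omega$ is invariant under both actions, and the formula
\[\phi_j(h\omega x)=\theta_\omega(h_j)\phi_j(\omega)x_j\qquad(h,x\in G)\]
holds for $j=1$. For $j=2,3$ it is immediate when $h\in G_{1j}$. When $h\in K_1$, it follows from $\xi_{1j}(k^{(1)}\omega)=\delta_\omega(k)^{-1}\xi_{1j}(\omega)$. So it holds in general.

Put $\phi=(\phi_1,\phi_2,\phi_3):\Omega\to G$. Let $q_x\in L^\infty(\Omega)$ be the projection given by $\{\phi=x\}$, and let $q^0_x\in\ell^\infty(G)$ be the projection given by $\{x\}$. Both families are partitions of unity permuted by the right translations. For the center valued trace $\mathrm{Tr}_Z$ of $B(\ell^2(G))\ovt N$, we get
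\[\mathrm{Tr}_Z(q_e)=\sum_x\mathrm{Tr}_Z(q_eq_x^0)=\sum_x\mathrm{Tr}_Z(q_{x^{-1}}q^0_e)=\mathrm{Tr}_Z(q^0_e).\]
Choose $y$ with $y^*y=q_e^0$ and $yy^*=q_e$. Then $U=\sum_x\mathsf r_xy\mathsf r_x^*$ is a unitary in $\Lt G$, and $Uq_x^0U^*=q_x$.

For $\beta=(\theta,\theta,\theta)\sigma\in\widehat H$, let $n_\beta=U^*1_{\{\theta_\omega=\theta\}}p_\sigma U$. Both $n_\beta$ and $\beta(h)^{-1}U^*w(h)Un_\beta$ commute with all $q_x^0$ and all $\mathsf r_x$. Hence they belong to $N$, which proves the proposition.
\end{proof}

We call a unital normal $*$-homomorphism $\Delta:M\to\wt M$ \textit{admissible} if it satisfies the following two conditions.
\begin{itemize}
\item[(a)] $\|E_N(a\Delta(x_\nu)b)\|_2\to0$ for all $a,b\in\wt M$, whenever $x_\nu\in M$ is bounded and tends weakly to $0$.
\item[(b)] $\Delta(M)\nprec_{\wt M}\wt S$.
\end{itemize}
Both conditions are invariant under unitary conjugacy. By Lemmas \ref{dual} and \ref{structure}(2), the dual coaction of every decomposition of $M$ is admissible.

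\begin{prop}\label{position}
Let $\Delta$ be admissible. After a unitary conjugacy, we have $\Delta(G)\subset\Lt G$ and $\Delta(T)\subset\Lt T$.
\end{prop}
\begin{proof}
By (a), $w=\Delta|_G$ is a mixing representation. We keep the notation $\Delta$ and $w$ after each conjugacy.

\medskip\noindent\textit{Step 1. We may assume that $\Delta(P)\subset\wt P$.}
Let $p\in w(G)'\cap\wt M$ be a non-zero projection. By Theorem \ref{afp}(2), a corner of $w(G)''p$ embeds into $\wt P$ or $\wt S$. Let $(\psi,v)$ be as in Theorem \ref{popa}. By Lemma \ref{mixing}(2) and Theorem \ref{afp}(1), $v^*v$ is a matrix over the same algebra, so $\psi(e)=v^*v$. In the second case, apply Theorem \ref{afp}(2) to $\wt S=\wt Q*_N\Lt{F_0}$. Lemma \ref{mixing}(2) excludes the second factor, so $\psi(G)''\prec_{\wt S}\wt Q$, and we compose the two intertwiners.

By maximality, we obtain partial isometries $v_k$ and mixing representations $\psi_k$ such that
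\[w(h)v_k=v_k\psi_k(h),\qquad v_k^*v_k\le\psi_k(e),\qquad\sum_kv_kv_k^*=1.\]
For each $k$, either $\psi_k$ is over $P$ and $v_k^*v_k=\psi_k(e)$, or $\psi_k$ is over $Q$. Let $I$ be the set of indices of the second kind. We claim that $I$ is empty.

Let $\mathcal X$ consist of the elements of $G$ and of $s^{\pm1}$, $d$, $z_j$ and $z_j^*$. This self-adjoint set generates $M$. For each $x\in\mathcal X$ there are an infinite subgroup $G_0\subset G$ and an injective homomorphism $\gamma:G_0\to G$ such that $gx=x\gamma(g)$ for $g\in G_0$. Indeed, take $G_0=G$, $T$, $T$, $F_j'$ and $F_j$, respectively. Then $y=v_k^*\Delta(x)v_l$ satisfies $\psi_k(g)y=y\psi_l(\gamma(g))$.

Let $k\in I$. By Lemma \ref{mixing}(4) and Theorem \ref{afp}(1), $y$ is a matrix over $\wt S$ if $l\in I$, and $y=0$ if $l\notin I$. So the row $V=(v_k)_{k\in I}$ satisfies $VV^*\in\Delta(M)'$ and $V^*\Delta(M)V\subset M_\infty(\wt S)$. By Lemma \ref{conj}(1) and (b), $I$ is empty.

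Lemma \ref{conj} now allows us to assume $w(G)\subset\wt P$. Since $w(T)''\nprec\wt R$ and $\Delta(D)$ commutes with $w(T)$, Theorem \ref{afp}(1) gives $\Delta(D)\subset\wt P$. Finally, $G$ and $D$ generate $P$.

\medskip\noindent\textit{Step 2. We may also assume that $w(G)\subset\Lt G$.}
Let $p\in w(G)'\cap\wt P$ be a non-zero projection. Theorem \ref{afp}(2) and Lemma \ref{mixing}(3) give $w(G)''p\prec_{\wt P}\Lt H$, and hence $w(G)''p\prec_{\wt P}\Lt G$. Let $(\psi,v)$ be as in Theorem \ref{popa}, and choose $p_\sigma\neq0$ in Lemma \ref{types}. We have $vp_\sigma\ne0$ by our support convention. Replacing $\psi$ by $\psi(\cdot)p_\sigma$ and $v$ by the polar part of $vp_\sigma$, we may assume that $\psi$ has type $\sigma$.

By Lemma \ref{mixing}(3) and Theorem \ref{afp}(1), $v^*v$ is a matrix over $\Lt H$. Write $v^*v=\sum_{\epsilon=0}^2y_\epsilon s^\epsilon$ with $y_\epsilon\in M_n(\Lt G)$. For $k\in K_1$,
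\[\psi(k)y_\epsilon=y_\epsilon\,s^\epsilon\psi(k)s^{-\epsilon}.\]
As $k$ varies, the left side is $i$-tight for $i\ne\sigma(1)$, and the right side is $i$-tight for $i\ne s^\epsilon\sigma(1)$. If $\epsilon\neq0$, this covers all $i$, so $y_\epsilon=0$ by \eqref{tight} and mixing. Thus $v^*v\in M_n(\Lt G)$, and we apply Lemma \ref{conj}(2) inside $\wt P$.

\medskip\noindent\textit{Step 3. We have $E_{\Lt H}(\Delta(d))=0$.}
Take the projections $p_\sigma$ of Lemma \ref{types} for $w$. Fix $\sigma,\sigma'\in S_3$ and $\epsilon\in\{0,1,2\}$, and let $y$ be the component of $p_\sigma\Delta(d)p_{\sigma'}$ in $\Lt Gs^\epsilon$. It commutes with $w(T)$. Put $l=\sigma^{-1}(1)$ and $l'=(s^\epsilon\sigma')^{-1}(1)$. For $k\in K$ and $t=(k,k,k)$, we have
\[y_k:=w(k^{(l)})\,y\,w(k^{(l')})^*s^{-\epsilon}=w(k^{(l)}t^{-1})\,y\,w(k^{(l')}t^{-1})^*s^{-\epsilon}\in\Lt G.\]
The first expression shows that $\{y_k\}$ is $2$-tight and $3$-tight. The second shows that it is $1$-tight, since $k^{(l)}t^{-1}$ has trivial $l$-th coordinate, and similarly for $l'$. Moreover,
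\[y_k(h)=E_N\big(h^{-1}p_\sigma\Delta(x_k)p_{\sigma'}s^{-\epsilon}\big),\qquad\text{where }x_k=k^{(l)}d\,(k^{(l')})^{-1}.\]
The $x_k$ are distinct words in \eqref{basis} and have bounded norm, so they tend weakly to zero as $k\to\infty$. By (a) and \eqref{tight}, $\|y\|_2=\|y_k\|_2\to0$. Hence $y=0$.

\medskip\noindent\textit{Step 4. We may also assume that $w(T)\subset\Lt T$.}
Let $p\in w(T)'\cap\Lt G$ be a non-zero projection. The element $p\Delta(d)\in\wt P$ is non-zero because $d$ is invertible. It commutes with $w(T)$ and is orthogonal to $\Lt H$. By Theorem \ref{afp}(1), $w(T)''p\prec_{\Lt H}\Lt C$.

For $x\in\Lt G$ we have $E_{\Lt C}(s^\epsilon xs^{\epsilon'})=s^\epsilon E_{\Lt T}(x)s^{\epsilon'}$. So Theorem \ref{popa} gives $w(T)''p\prec_{\Lt G}\Lt T$. For the corresponding pair $(\psi,v)$, Lemma \ref{escape} shows that $v^*v\in M_n(\Lt T)$. We conclude by Lemma \ref{conj}(2), applied inside $\Lt G$.
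\end{proof}

We can now determine all admissible embeddings.

\begin{thm}\label{embedding}
Let $N$ be a tracial von Neumann algebra and $\Delta:M\to M\ovt N$ admissible. There are $U\in\U(M\ovt N)$ and a representation $\pi:\Lambda\to\U(N)$ such that
\[U^*\Delta(av_\lambda)U=av_\lambda\otimes\pi(\lambda)\qquad\text{for all }a\in A,\ \lambda\in\Lambda.\]
\end{thm}
\begin{proof}
By Propositions \ref{position} and \ref{grouplike}, we may assume that $\Delta(h)=\sum_\beta\beta(h)\otimes\pi_\beta(h)$ for $h\in G$. If $n_\beta\ne0$, then $y=n_\beta\Delta(z_1)n_{\beta'}$ is non-zero for some $\beta'$. It satisfies
\[(\beta(f')\otimes\pi_\beta(f'))\,y=y\,(\beta'(f)\otimes\pi_{\beta'}(f))\qquad(f\in F_1).\]
By Lemma \ref{structure}(4), $\beta\in H$. After conjugating by the unitary $\sum_\beta\beta\otimes n_\beta$, we thus have
\[\Delta(h)=h\otimes\pi_0(h)\qquad(h\in G)\]
for a representation $\pi_0:G\to\U(N)$.

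By Lemma \ref{structure}(3), there are $g_\nu\in G$ such that $g_\nu xg_\nu^{-1}\to0$ weakly whenever $\tau(x)=0$. The norm $\|E_N(\Delta(g_\nu xg_\nu^{-1}))\|_2$ does not depend on $\nu$. So (a) yields
\begin{equation}\label{trace}
E_N(\Delta(x))=\tau(x)1\qquad\text{for all }x\in M.
\end{equation}

Since $\Delta(D)$ commutes with $\Delta(T)$, Lemma \ref{structure}(3) also gives $\Delta(D)\subset D\otimes N$. Let $e_1,\dots,e_6$ be the minimal projections of $D$, in order of increasing trace. Write $\Delta(e_j)=\sum_ie_i\otimes q_{ij}$. The $q_{ij}$ are projections with
\[\sum_jq_{ij}=1,\qquad\sum_i\tau(e_i)q_{ij}=\tau(e_j)1,\]
where the second equality is \eqref{trace}. It forces $q_{ij}=0$ for $i>j$. By induction on $j$, we get $q_{jj}=1$. Hence $\Delta(x)=x\otimes1$ for $x\in D$.

In particular $\Delta(s)=s\otimes1$, and so $\pi_0(shs^{-1})=\pi_0(h)$ for $h\in G$. The three commuting groups $\pi_0(K_l)$ therefore coincide, and they are abelian. As $K$ is perfect, $\pi_0$ is trivial. We have shown that $\Delta(x)=x\otimes1$ for all $x\in P$.

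Now $(z_j^*\otimes1)\Delta(z_j)$ commutes with $F_j\otimes1$. By Lemma \ref{structure}(1), $\Delta(z_j)=z_j\otimes c_j$ with $c_j\in\U(N)$. Applying \eqref{trace} to $z_i^*z_j$, we see that $c_i=c_j$ whenever $\tau(z_i^*z_j)\neq0$. So all $z_j\in A_1$ have the same unitary $c$. The relation $\mathsf{xy}=i\mathsf z$ gives $c^2=c$, that is, $c=1$. Thus $\Delta(x)=x\otimes1$ on $A_1$. The remaining $z_j$ give $\Delta(v_\lambda)=v_\lambda\otimes\pi(\lambda)$, and the theorem follows from the definition of $A$.
\end{proof}

This gives a description of all decompositions of $M$ over a factor.

\begin{thm}\label{general}
Let $M=B\rtimes\Gamma$ be a cocycle crossed product decomposition, where $B$ is a factor. There are $m\ge1$, a unitary $U\in M_m(\C)\otimes M$, a subgroup $\Sigma\subset\Gamma\times\Lambda$ which projects onto both factors, and a projective unitary representation $\rho$ of $\Sigma$ on $\C^m$, with the following properties.
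\begin{enumerate}
\item For every $\lambda\in\Lambda$, the matrices $\rho(g,\lambda)$ with $(g,\lambda)\in\Sigma$ form an orthonormal basis of $M_m(\C)$.
\item For every $g\in\Gamma$, the space $U^*(M_m(\C)\otimes Bu_g)U$ has the same $\|\cdot\|_2$-closure as the span of the elements $\rho(g,\lambda)\otimes av_\lambda$, where $a\in A$ and $(g,\lambda)\in\Sigma$.
\end{enumerate}
In particular, $\Gamma_0=\Sigma\cap\Gamma$ and $\Lambda_0=\Sigma\cap\Lambda$ are normal subgroups, $|\Gamma_0|=m^2$, and $\Gamma/\Gamma_0\cong\Lambda/\Lambda_0$.
\end{thm}
\begin{proof}
Let $\Delta$ be the dual coaction, extended entrywise to matrices. Theorem \ref{embedding} gives a unitary $V\in M\ovt L(\Gamma)$ with $\Delta(a)V=V(a\otimes1)$ for all $a\in A$. By Lemma \ref{dual}(3), $A\prec_MB$. In particular, $B$ is a $\mathrm{II}_1$ factor. Take $\psi:A\to M_n(B)$ and $v$ as in Theorem \ref{popa}. Since $A'\cap M=\C$, we have $vv^*=1$. Put
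\[p=\psi(1),\qquad r=v^*v,\qquad\mathcal D=\psi(A)'\cap pM_n(M)p.\]
Then $r$ is a minimal projection of $\mathcal D$. Let $z$ be its central support in $\mathcal D$.

The element $y=\Delta(v)^*V(v\otimes1)$ commutes with $\Delta(\psi(A))=\psi(A)\otimes1$, so $y\in\mathcal D\ovt L(\Gamma)$. We have $y^*y=r\otimes1$ and $yy^*=\Delta(r)$. Hence $\Delta(r)\le z\otimes1$. Applying $\mathrm{id}\otimes\tau$ gives $E_B(r)\le z$, and so $z=p$. Thus $\mathcal D$ is a matrix algebra, and $\psi$ is a finite multiple of the inclusion $A\subset M$.

Cut $\psi$ by a minimal projection of $\mathcal D\cap M_n(B)$. Its non-normalized trace is an integer $m$, so it is equivalent over $B$ to the unit of $M_m(B)$. We obtain a unitary $U\in M_m(\C)\otimes M$ such that the spaces $B_g=U^*(M_m(\C)\otimes Bu_g)U$ satisfy
\[1\otimes A\subset B_e,\qquad(1\otimes A)'\cap B_e=\C.\]

The $A$-bimodules $L^2(A)v_\lambda$ are irreducible and pairwise inequivalent. So the closure of $B_g$ is $\bigoplus_\lambda\mathcal X_{g,\lambda}\otimes L^2(A)v_\lambda$, for certain subspaces $\mathcal X_{g,\lambda}\subset M_m(\C)$. For each $\lambda$ we have the orthogonal decomposition $M_m(\C)=\bigoplus_g\mathcal X_{g,\lambda}$. Moreover,
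\[\mathcal X_{g,\lambda}\mathcal X_{g',\lambda'}\subset\mathcal X_{gg',\lambda\lambda'},\qquad\mathcal X_{g,\lambda}^*=\mathcal X_{g^{-1},\lambda^{-1}},\qquad\mathcal X_{e,e}=\C.\]
Hence each non-zero $\mathcal X_{g,\lambda}$ is spanned by a unitary $\rho(g,\lambda)$. The corresponding pairs $(g,\lambda)$ form a subgroup $\Sigma$ with the required properties. The last assertion follows from (1) and Goursat's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{structure}(1), $\Lambda\curvearrowright A$ is an outer action on a $\mathrm{II}_1$ factor which extends the given action. Apply Theorem \ref{general}. The finite normal subgroup $\Gamma_0$ is trivial, so $m=1$ and $\Sigma$ is the graph of a surjective homomorphism $\delta:\Lambda\to\Gamma$. Statement (2) of that theorem is then the desired conclusion.
\end{proof}

\begin{rem}
Conversely, let $(\Sigma,\rho)$ be as in Theorem \ref{general} and satisfy (1). The spans in (2) define a decomposition of $M_m(\C)\otimes M$ over a $\mathrm{II}_1$ factor, and hence one of $M$ by amplification. So every possibility listed in the theorem occurs.
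\end{rem}

\section{APPLICATIONS TO REGULAR SUBALGEBRAS}
We keep the factor $M=P*_RS=A\rtimes\Lambda$ of the previous section. A regular subalgebra of a $\mathrm{II}_1$ factor is either diffuse or finite dimensional. Indeed, the supremum of its minimal projections of a given trace is invariant under the normalizer.

\begin{lem}\label{noreg}
Let $B\subset M$ be diffuse and regular. Then $B\nprec_MP$ and $B\nprec_MS$, and $B$ is not amenable relative to $R$.
\end{lem}
\begin{proof}
Let $Y$ be $P$ or $S$. There is a unitary $y\in M$ with $E_Y(y^*xy)=\tau(x)$ for all $x\in Y$. For $Y=S$ take $y=s$, and for $Y=P$ take $y=z_1sz_1$. In both cases the formula follows from freeness over $R$, since $E_R(s)=E_R(z_1)=0$ and $F\cap s^{-1}Fs=\{e\}$. Thus the closed span $\mathcal K$ of $YyY$ is a coarse $Y$-bimodule.

Suppose that $B\prec Y$, and take $(\psi,v)$ as in Theorem \ref{popa}. Let $u$ normalize $B$, and let $\xi$ be the entrywise projection of $v^*uv$ onto $\mathcal K$. Then $\psi(ubu^*)\xi=\xi\psi(b)$ for all $b\in B$. Letting $b$ run through unitaries which tend weakly to zero, we get $\xi=0$.

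By regularity, $v_k^*Mv_k\perp\mathcal K$ for every entry $v_k$ of $v$. It follows that $v_kyYv_k^*=0$. Choose $v_k\ne0$. Since $Y'\cap M=\C$, the span of $Yv_k^*M$ is dense in $L^2(M)$. So $v_ky=0$, which is absurd.

The first part applies in particular to $M$ itself. If $B$ were amenable relative to $R$, Theorem \ref{afp}(3) would therefore show that $M$ is amenable relative to $R$. Property (T) would give $L(G)\prec_MR$, contrary to Lemma \ref{mixing}(2) for $N=\C$.
\end{proof}

\begin{thm}\label{regular}
Let $B\subset M$ be an infinite dimensional regular von Neumann subalgebra. Then $B'\cap M$ is finite dimensional. For every minimal projection $q\in B'\cap M$, the inclusion $Bq\subset qMq$ is an amplification of
\[\{\rho(\lambda)\otimes av_\lambda\mid a\in A,\ \lambda\in\Lambda_0\}''\subset M_m(\C)\otimes M,\]
where $\Lambda_0\subset\Lambda$ is a normal subgroup and $\rho$ is an irreducible projective representation of $\Lambda_0$ on $\C^m$.
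\end{thm}
\begin{proof}
The algebra $B$ is diffuse, and $B'\cap M$ is regular. Suppose that $B'\cap M$ is diffuse. By Lemma \ref{noreg}, $B'\cap M\nprec R$. By \cite[Corollary F.14]{BO}, it contains an abelian subalgebra $Z$ with $Z\nprec R$. The normalizer of $Z$ contains $\U(B)$. So Theorem \ref{afp}(3) shows that $B\prec P$, or $B\prec S$, or $B$ is amenable relative to $R$. This contradicts Lemma \ref{noreg}. Hence $B'\cap M$ is finite dimensional.

Let $q\in B'\cap M$ be minimal. Then $Bq\subset qMq$ is an irreducible $\mathrm{II}_1$ subfactor. If $u$ normalizes $B$ and $quq\neq0$, then $q$ and $uqu^*$ lie in the same matrix summand of $B'\cap M$. So there is $c\in\U(B'\cap M)$ such that $c^*u$ commutes with $q$. Then $quq$ is a scalar multiple of $c^*uq$, which normalizes $Bq$. Thus $Bq$ is regular in $qMq$.

Amplifying by $\tau(q)^{-1}$, we obtain a cocycle crossed product decomposition of $M$ over a factor. We apply Theorem \ref{general}(2) with $g=e$. The restriction of $\rho$ to $\Lambda_0$ is irreducible because the inclusion is.
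\end{proof}

\begin{rem}
Let $M=B\rtimes\Gamma$ be any cocycle crossed product decomposition. Theorem \ref{embedding} and Lemma \ref{dual}(3) give $A\prec_MB$, so $B$ is infinite dimensional. By Theorem \ref{regular}, its center is finite dimensional. The decomposition is therefore induced from a finite index subgroup of $\Gamma$ acting on a factor, and Theorem \ref{general} applies after amplification.
\end{rem}

\begin{proof}[Proof of Theorem \ref{simple}]
Take $\Lambda=\{e\}$, so that $M=A\supset A_0$. Let $B\subset M$ be regular and infinite dimensional. In Theorem \ref{regular} we have $m=1$, and so $Bq=qMq$ for every minimal projection $q\in B'\cap M$. Write $1$ as a finite sum of such projections $q_i$. Each $L^2(M)q_i$ is finitely generated over $q_iMq_i=Bq_i$. Hence $B$ has finite index.
\end{proof}

\end{document}
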